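\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}
\newtheorem{example}[defn]{Example}
\theoremstyle{remark}
\newtheorem{rem}[defn]{Remark}

\newcommand{\M}{\mathcal{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Lip}{\mathrm{Lip}_{c}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Ric}{\mathrm{Ric}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\begin{document}
\title{Dimension-Free Eigenvalue Gaps from Isoperimetric Minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the
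Laplacian of a weighted Riemannian manifold satisfying $\mathrm{CD}(0,\infty)$,
or of a log-concave probability density on $\R^n$. We prove that, with a
universal constant $C$,
\[
\sqrt{\lambda_{k+l}}\le\sqrt{\lambda_k}+C\sqrt{\lambda_l},\qquad k\ge0,\ l\ge1 .
\]
The case $l=1$ answers, in a stronger additive form, the question of Funano and
Shioya whether $\lambda_{k+1}/\lambda_k$ is universally bounded. Iteration gives
$\lambda_k\le C'(k/l)^2\lambda_l$ for all $k\ge l\ge 1$. Both bounds are optimal
up to the constants. The method extends to Dirichlet and Schr\"odinger operators
and to multi-way Cheeger constants.
\end{abstract}

\maketitle

\section{Introduction}

We work on a weighted manifold subject to two hypotheses.

\begin{condition}[Smoothness]\label{cond:smooth}
$\M$ is a smooth, complete, connected Riemannian manifold without boundary, of
any dimension $n\ge1$. It carries a probability measure
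$\mu=e^{-V}\mathrm{vol}$ with $V\in C^\infty(\M)$.
\end{condition}

\begin{condition}[Convexity]\label{cond:convex}
The condition $\mathrm{CD}(0,\infty)$ holds, that is,
$\Ric_V:=\Ric+\nabla^2V\ge0$.
\end{condition}

Let $L=\Delta-\nabla V\cdot\nabla$ be the weighted Laplacian and $P_t=e^{tL}$
its semigroup. Integrals are taken against $\mu$ unless another measure is shown,
and $\|\cdot\|$ is the norm of $L^2(\mu)$. We write $\Lip$ for the compactly
supported Lipschitz functions and $W^{1,2}$ for their closure in the Sobolev
norm. The letters $C,C_0,C_1,c,\dots$ denote positive universal constants. In
particular they do not depend on $n$.

\begin{defn}
Let $\Omega\subseteq\M$ be open and nonempty, and let $W\ge0$ be a locally
bounded measurable function on $\Omega$. Let $H=-L+W$ be the self-adjoint
operator given by the closure of the form $\int(|\nabla f|^2+W|f|^2)$ on
$\Lip(\Omega)$. For an interval $I$, let $N(I)$ be the rank, possibly infinite,
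of the spectral projection of $\sqrt H$ on $I$. The min--max values of $H$ are
\[
E_j:=\inf\bigl\{t^2:t\ge0,\ N([0,t])\ge j\bigr\},\qquad j\ge1 .
\]
For $\Omega=\M$ and $W=0$ we write $\lambda_k:=E_{k+1}$, $k\ge0$.
\end{defn}

When the spectrum is discrete, for instance when $\M$ is compact, these numbers
are the eigenvalues counted with multiplicity.

\begin{defn}
The perimeter $\Per(A)$ of a Borel set is the infimum of
$\liminf_j\int|\nabla g_j|$ over nonnegative $g_j\in\Lip$ converging to
$\mathbf 1_A$ in $L^1(\mu)$. The multi-way Cheeger constants are
\[
h_k:=\inf\ \max_{0\le i\le k}\frac{\Per(A_i)}{\mu(A_i)},\qquad k\ge1,
\]
where $A_0,\dots,A_k$ range over disjoint sets of positive measure. Thus
$h:=h_1=\inf\{\Per(A)/\mu(A):0<\mu(A)\le1/2\}$ is the usual Cheeger constant.
\end{defn}

Cheeger's inequality \cite{Cheeger} gives $h\le2\sqrt{\lambda_1}$. Under
Condition \ref{cond:convex}, Buser's converse \cite{Buser} holds in the
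dimension-free form $\sqrt{\lambda_1}\le Ch$, due to Ledoux \cite{Ledoux}.
For closed manifolds, Funano and Shioya \cite{FS} bounded $\lambda_k/\lambda_1$
by a function of $k$ alone. Funano \cite{Funano13} made this bound exponential
in $k$, and Liu \cite{Liu} obtained
\begin{equation}\label{eq:liu}
\lambda_k\le641\,k^2\lambda_1,\qquad h_k\le Ck\sqrt{\ln(1+k)}\,h_1 .
\end{equation}

These results compare everything with the bottom of the spectrum. Funano and
Shioya asked whether neighbouring eigenvalues are also comparable:
\begin{equation}\label{eq:question}
\text{is }\ \lambda_{k+1}\le C\lambda_k\ \text{ for all }k\ge1\,?
\end{equation}
See \cite{FS,Liu,Funano24}. For the Neumann problem on convex domains in $\R^n$,
Funano \cite{Funano24} proved this with $Cn^4$ in place of $C$. We also recall a
recent preprint of Tang and Zhang \cite{TZ} with sharp constants for the lowest
ratios on convex domains, such as $\lambda_2\le4\lambda_1$; we make no claim
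about sharp constants. Whatever their constants, bounds of the types
\eqref{eq:liu} and \eqref{eq:question} allow a gap of size $\sqrt{\lambda_k}$
between $\sqrt{\lambda_k}$ and $\sqrt{\lambda_{k+1}}$. They also do not bound
$\lambda_{2k}/\lambda_k$ uniformly in $k$. We obtain the optimal order for both
quantities, and \eqref{eq:question} follows.

Our basic result says that every sufficiently long window contains as many
frequencies as the first one.

\begin{theorem}[Spectral Windows]\label{thm:window}
There is a universal constant $C_0$ such that, under Conditions
\ref{cond:smooth} and \ref{cond:convex}, every operator $H$ as above satisfies
\begin{equation}\label{eq:window}
N\bigl((t,t+C_0\kappa]\bigr)\ge N\bigl([0,\kappa]\bigr)
\qquad\text{for all }t\ge0\text{ and }\kappa\ge h .
\end{equation}
\end{theorem}

For the Laplacian itself this takes the following form.

\begin{theorem}[Subadditivity of Frequencies]\label{thm:main}
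Under Conditions \ref{cond:smooth} and \ref{cond:convex}, for all $k\ge0$ and
$l\ge1$,
\begin{align}
\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}&\le C_0h,\label{eq:gap}\\
\sqrt{\lambda_{k+l}}&\le\sqrt{\lambda_k}+2C_0\sqrt{\lambda_l}.\label{eq:subadd}
\end{align}
Consequently,
\begin{equation}\label{eq:ratio}
\lambda_k\le16\,C_0^2\,(k/l)^2\lambda_l,\qquad k\ge l\ge1 .
\end{equation}
\end{theorem}

The case $k=0$ of \eqref{eq:gap} is the Buser--Ledoux inequality, so
\eqref{eq:gap} extends that inequality to every gap in the spectrum. We know of
no earlier proof of \eqref{eq:gap} or \eqref{eq:subadd}, even with a constant
depending on $n$. Inequality \eqref{eq:ratio} contains the first bound in
\eqref{eq:liu}, apart from the value of the constant, and it answers
\eqref{eq:question}.

\begin{theorem}[Dirichlet and Schr\"odinger Operators]\label{thm:dirichlet}
Under Conditions \ref{cond:smooth} and \ref{cond:convex}, for every $\Omega$,
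every $W\ge0$ and all $k,l\ge1$,
\begin{equation}\label{eq:dirichlet}
\sqrt{E_{k+l}}\le\sqrt{E_k}+C_0\max\{h,\sqrt{E_l}\}.
\end{equation}
The maximum is at most $2\sqrt{E_l}$ if $l\ge2$ or if $\mu(\Omega)\le1/2$.
\end{theorem}

For the Dirichlet Laplacian on a Euclidean domain, a gap bound of this type with
$l=1$ is due to Chen, Zheng and Yang \cite{CZY}. They multiply the first
eigenfunction by a plane wave. Our main task is to construct a substitute for
plane waves on $\M$.

The first step of that construction also removes the logarithm from
\eqref{eq:liu}, and does so for every pair of indices.

\begin{theorem}[Multi-Way Cheeger Constants]\label{thm:multiway}
Under Conditions \ref{cond:smooth} and \ref{cond:convex},
\[
h_k\le9\left\lceil\frac{k+1}{l+1}\right\rceil h_l,\qquad k\ge l\ge1 .
\]
\end{theorem}

Convex domains are not covered by Condition \ref{cond:smooth}, but they can be
reached by approximation.

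\begin{theorem}[Log-Concave Measures]\label{thm:logconcave}
Let $\mu$ be a probability measure on $\R^n$ with a log-concave density, not
necessarily smooth or of full support. Let $\lambda_0\le\lambda_1\le\cdots$ be
the min--max values in $L^2(\mu)$ of the form $\int|\nabla f|^2$ on
$\Lip(\R^n)$. Then \eqref{eq:subadd} and \eqref{eq:ratio} hold.
\end{theorem}

\begin{example}[Convex Domains and Optimality]
Theorem \ref{thm:logconcave} applies to the Neumann eigenvalues of every bounded
convex domain. On $[0,\pi]$ we have $\sqrt{\lambda_k}=k$. Hence
$\sqrt{\lambda_{k+l}}=\sqrt{\lambda_k}+\sqrt{\lambda_l}$ and
$\lambda_k=(k/l)^2\lambda_l$ for all indices. Thin boxes have the same
eigenvalues in any dimension, up to any prescribed index. On the unit circle,
$\sqrt{\lambda_k}=\lceil k/2\rceil$ and $h_k=(k+1)/\pi$. So \eqref{eq:gap},
\eqref{eq:subadd}, \eqref{eq:ratio} and Theorem \ref{thm:multiway} are optimal
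up to their constants.
\end{example}

\begin{rem}
Our starting point is an idea of Yu \cite{Yu}. He takes an isoperimetric
minimizer, controls the growth of its neighbourhoods by its isoperimetric ratio,
and uses the exponential of the distance $\rho$ to the minimizer as a test
function in a log-Sobolev inequality. The use of minimizers in comparison
arguments goes back to Gromov \cite{Gromov} and Buser \cite{Buser}.

We use the two exponentials $e^{\pm s\rho}$ to produce an approximate
eigenfunction of frequency $s$. The obvious candidate $e^{is\rho}$ is familiar
from the study of essential spectra \cite{Wang,CL}. It is too rough here,
because $L\rho$ is only a measure. We therefore smooth the two real exponentials
by the heat flow, and only then combine them into an oscillating function.
\end{rem}

\section{Proof of Theorem \ref{thm:window}}

The proof rests on three lemmas. The first records what the minimizer provides.
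The second turns two real exponentials into an oscillating function. The third
constructs the plane waves.

We use the following known facts, valid under Conditions \ref{cond:smooth} and
\ref{cond:convex}.

\begin{itemize}
\item[(F1)] The isoperimetric profile $I(a)=\inf\{\Per(A):\mu(A)=a\}$ is concave
on $(0,1)$ \cite{Milman}. Hence $I(a)/a$ is nonincreasing and $h=2I(1/2)$.

\item[(F2)] The value $I(1/2)$ is attained by an open set $A$. Its boundary is
the union of a smooth hypersurface $\Sigma$ and a closed
$\mathcal H^{n-1}$-null set, and $\Per(A)=\sigma(\Sigma)>0$, where
$\sigma=e^{-V}\mathcal H^{n-1}|_\Sigma$. Every point of $\partial A$ that is
nearest to a point of $\M\setminus\partial A$ lies in $\Sigma$
\cite{Morgan03,Gromov,Milman}.

\item[(F3)] Put $\rho=d(\cdot,\partial A)$. For $x\in\Sigma$, let $\gamma_x$ be
the outward unit-speed normal geodesic, and let
$c_x=\sup\{t:\rho(\gamma_x(t))=t\}$. Then, for $f\ge0$,
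\[
\int_{\M\setminus A}f=\int_\Sigma\int_0^{c_x}f(\gamma_x(t))J_x(t)\dd t\dd\sigma(x).
\]
Here $J_x(0)=1$, $J_x'(0)$ is the weighted mean curvature at $x$, and $\ln J_x$
is concave on $[0,c_x)$. The same holds in $A$ with the inward normals, for which
the mean curvature changes sign. This is the pointwise form of the
Heintze--Karcher inequality \cite{HK,Morgan05}.

\item[(F4)] $|\nabla P_tf|\le P_t|\nabla f|$ for bounded Lipschitz $f$. For
smooth $f$, Bochner's formula reads
$\frac12L|\nabla f|^2=\Gamma_2(f)+\nabla f\cdot\nabla Lf$, where
$\Gamma_2(f)=|\nabla^2f|^2+\Ric_V(\nabla f,\nabla f)$ \cite{BGL}.
\end{itemize}

\begin{lemma}[Distance Lemma]\label{lem:distance}
Let $g\in\Lip$ be nonnegative. For every Borel function $\eta\ge0$ on
$[0,\infty)$,
\begin{equation}\label{eq:trace}
\int\eta(\rho)\,g\le2\Bigl(\int_0^\infty\eta(t)\dd t\Bigr)\int(hg+|\nabla g|).
\end{equation}
For every bounded Lipschitz function $\theta\ge0$ on $[0,\infty)$ with
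$\theta(0)=0$,
\begin{equation}\label{eq:laplace}
-\int\theta(\rho)\,\nabla\rho\cdot\nabla g\le\int\bigl(h\theta(\rho)+\theta'(\rho)\bigr)g .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:distance}]
Every set $B$ satisfies $\Per(B)\ge h/2-h|\mu(B)-1/2|$, with equality for $B=A$.
Taking first variations shows that the weighted mean curvature of $\Sigma$ lies
in $[-h,h]$. By (F3),
\begin{equation}\label{eq:growth}
J_x'\le hJ_x\quad\text{on }[0,c_x),\text{ on both sides of }\Sigma .
\end{equation}

To prove \eqref{eq:trace} we may assume $g\le1$. The level sets of
$(1-g)\mathbf 1_A$ have measure at most $1/2$, so the coarea formula gives
\[
\int_\Sigma(1-g)\dd\sigma+\int_A|\nabla g|\ge h\int_A(1-g).
\]
Since $\sigma(\Sigma)=h\mu(A)$, this says
\begin{equation}\label{eq:boundary}
\int_\Sigma g\dd\sigma\le\int_A(hg+|\nabla g|).
\end{equation}
Along almost every outward geodesic, \eqref{eq:growth} gives, for $t<c_x$,
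\[
g(\gamma_x(t))J_x(t)\le g(x)+\int_0^{c_x}(hg+|\nabla g|)(\gamma_x(\tau))\,J_x(\tau)\dd\tau .
\]
Multiply by $\eta(t)$, integrate in $t$ and $x$, and use \eqref{eq:boundary}.
This bounds the integral of $\eta(\rho)g$ over $\M\setminus A$ by half the right
side of \eqref{eq:trace}. Exchanging $A$ and its complement bounds the integral
over $A$ in the same way.

For \eqref{eq:laplace}, write $g$ also for $g\circ\gamma_x$. By
\eqref{eq:growth},
\[
(\theta gJ_x)'\le\theta g'J_x+(h\theta+\theta')gJ_x .
\]
The function $\theta gJ_x$ is nonnegative and vanishes at $0$. Hence the integral
of the right side over $(0,c_x)$ is nonnegative. Since
$g'=\nabla\rho\cdot\nabla g$ almost everywhere, integration over $\Sigma$, on
both sides, gives \eqref{eq:laplace}.
\end{proof}

On the real line, the next lemma turns $e^{sx}$ and $e^{-sx}$ into $e^{isx}$. It
shows that under $\mathrm{CD}(0,\infty)$ the same algebra loses only a constant
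factor.

\begin{lemma}[Rotation Lemma]\label{lem:rotation}
Let $s>0$, and let $\phi_+,\phi_-$ be smooth positive functions with
$|\nabla\ln\phi_\pm|\le s$. Put
\[
U_\pm:=\frac{(L-s^2)\phi_\pm}{\phi_\pm},\qquad R:=|U_+|+|U_-|,\qquad
u:=\phi_+^{(1+i)/2}\phi_-^{(1-i)/2}.
\]
Then $|u|^2=\phi_+\phi_-$, $|\nabla u|\le s|u|$ and
$|(L+s^2)u|\le(R+4s^2)|u|$. Moreover, for every real $F\in\Lip$,
\begin{equation}\label{eq:rotation}
\int F^2|(L+s^2)u|^2\le C\int\bigl(F^2R^2+s^2|\nabla F|^2\bigr)|u|^2 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:rotation}]
Put $v_\pm=\ln\phi_\pm$, $p=v_++v_-$ and $m=e^p=|u|^2$. Define
\[
Y_\pm:=s^2-|\nabla v_\pm|^2\ge0,\qquad X:=s^2+\nabla v_+\cdot\nabla v_-\le2s^2 .
\]
Write $\dv$ for the divergence with respect to $\mu$, so that $L=\dv\nabla$. Then
\begin{equation}\label{eq:basic}
2X=Y_++Y_-+|\nabla p|^2,\quad Lv_\pm=U_\pm+Y_\pm,\quad
\dv(m\nabla v_\pm)=m(U_\pm+X).
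\end{equation}
In particular $0\le Y_\pm\le2X$ and $|\nabla p|^2\le2X$.

Let $\alpha=(1+i)/2$, so that $u=\exp(\alpha v_++\bar\alpha v_-)$,
$\alpha^2=i/2$ and $|\alpha|^2=1/2$. A direct computation gives
$|\nabla u|^2=\frac12(|\nabla v_+|^2+|\nabla v_-|^2)|u|^2$ and
\begin{equation}\label{eq:Lu}
\frac{(L+s^2)u}{u}=\alpha U_++\bar\alpha U_-+\frac{Y_++Y_-}{2}+X .
\end{equation}
The modulus of \eqref{eq:Lu} is at most $R+2X$. This proves the pointwise
assertions.

Introduce the notation
\[
\|f\|_*^2:=\int F^2m|f|^2,\qquad
\varepsilon:=\|R\|_*+s\Bigl(\int m|\nabla F|^2\Bigr)^{1/2},\qquad x:=\|X\|_* .
\]
It suffices to prove $x\le C\varepsilon$. All integrals below are finite because
$F$ has compact support. If $Z$ is a smooth vector field with $|Z|\le sz$, then
integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:ibp}
\Bigl|\int F^2\dv(mZ)\Bigr|\le2\varepsilon\|z\|_* .
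\end{equation}
We apply this to three vector fields.

\emph{Step 1: the Hessians.} We have
$\nabla^2v_+\nabla v_+=-\frac12\nabla Y_+$. Bochner's formula and
\eqref{eq:basic} therefore give
\[
\tfrac1m\dv(m\nabla^2v_+\nabla v_+)
=\Gamma_2(v_+)+\tfrac12\nabla(v_+-v_-)\cdot\nabla Y_++\nabla v_+\cdot\nabla U_+ .
\]
Put $Z=\nabla^2v_+\nabla v_+-\frac12Y_+\nabla(v_+-v_-)-U_+\nabla v_+$. By the
last identity in \eqref{eq:basic},
\[
\Gamma_2(v_+)=\tfrac1m\dv(mZ)+\tfrac12Y_+(U_+-U_-)+U_+(U_++X).
\]
The last two terms together are at most $R(2X+R)$. Condition \ref{cond:convex}
gives $|Z|\le s(\Gamma_2(v_+)^{1/2}+2X+R)$. By \eqref{eq:ibp}, the number
$\gamma_+=\|\Gamma_2(v_+)^{1/2}\|_*$ satisfies
\[
\gamma_+^2\le2\varepsilon\gamma_++6\varepsilon x+3\varepsilon^2,
\qquad\text{so}\qquad\gamma_+\le3\varepsilon+\sqrt{6\varepsilon x}.
\]
The same bound holds for $v_-$. Since $\Ric_V\ge0$, the function
$\Gamma_2^{1/2}$ obeys the triangle inequality. Hence
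\begin{equation}\label{eq:step1}
\gamma:=\|\Gamma_2(p)^{1/2}\|_*\le6\varepsilon+5\sqrt{\varepsilon x}.
\end{equation}

\emph{Step 2: the gradient of $p$.} By \eqref{eq:basic},
\[
\tfrac1m\dv(m|\nabla p|^2\nabla p)
=|\nabla p|^2(2X+U_++U_-)+2\nabla^2p(\nabla p,\nabla p).
\]
Put $y=\||\nabla p|^2\|_*$. Using $2X\ge|\nabla p|^2$, $|\nabla p|\le2s$ and
\eqref{eq:ibp}, we get $y^2\le4\varepsilon y+\varepsilon y+2\gamma y$. Thus
\begin{equation}\label{eq:step2}
y\le2\gamma+5\varepsilon .
\end{equation}

\emph{Step 3: the amplitude.} Put $a=e^{p/2}$, $q=La/a$ and
$b=\Gamma_2(a)^{1/2}/a$. We have
$\nabla^2a/a=\frac12\nabla^2p+\frac14\nabla p\otimes\nabla p$. Together with
\eqref{eq:basic}, this gives
\[
q=X+\tfrac12(U_++U_-)-\tfrac14|\nabla p|^2,\qquad
b\le\tfrac12\Gamma_2(p)^{1/2}+\tfrac14|\nabla p|^2 .
\]
By Bochner's formula,
\[
m(b^2-q^2)=\dv\bigl(\nabla^2a\,\nabla a-(La)\nabla a\bigr).
\]
Since $|\nabla a|\le sa$, the field on the right has length at most
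$ms(b+|q|)$. So \eqref{eq:ibp} gives
$\|q\|_*^2\le\|b\|_*^2+2\varepsilon(\|b\|_*+\|q\|_*)$, that is,
$\|q\|_*\le\|b\|_*+2\varepsilon$. With \eqref{eq:step2} and \eqref{eq:step1},
\[
x\le\|q\|_*+\frac\varepsilon2+\frac y4
\le\frac\gamma2+\frac y2+\frac{5\varepsilon}2
\le\frac{3\gamma}2+5\varepsilon
\le14\varepsilon+\frac{15}2\sqrt{\varepsilon x}.
\]
Hence $x\le85\varepsilon$, and \eqref{eq:rotation} follows from \eqref{eq:Lu}.
\end{proof}

\begin{lemma}[Plane-Wave Lemma]\label{lem:wave}
Let $s\ge\kappa\ge h$, and let $F\in W^{1,2}$ be real and nonzero with
$\|\nabla F\|\le\kappa\|F\|$. Then there is a smooth function
$u:\M\to\mathbb C$ such that $|u|^2\le2$, $|\nabla u|^2\le2s^2$, $Lu$ is bounded,
and
\begin{equation}\label{eq:wave}
\|Fu\|^2\ge\tfrac14\|F\|^2,\qquad\|F(L+s^2)u\|\le Cs\kappa\|F\| .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:wave}]
\emph{Step 1: a modified distance.} Let $\delta=1/(48\kappa)$. By density,
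\eqref{eq:trace} applies to $g=F^2$ and gives
\[
\int_{\{\rho\le2\delta\}}F^2\le4\delta\int\bigl(hF^2+2|F||\nabla F|\bigr)
\le12\delta\kappa\|F\|^2=\tfrac14\|F\|^2 .
\]
Choose $D>3\delta$ so large that
$\int_{\{\rho\ge D-\delta\}}F^2\le\frac14\|F\|^2$. Let
$\theta,\chi:[0,\infty)\to[0,1]$ be the piecewise linear functions with slopes
$0,\pm1/\delta$ determined as follows. The function $\theta$ equals $1$ on
$[\delta,D]$ and vanishes at $0$ and on $[D+\delta,\infty)$. The function $\chi$
equals $1$ on $[2\delta,D-\delta]$ and vanishes outside $[\delta,D]$. Put
\[
r:=\int_0^\rho\theta(t)\dd t,\qquad G:=\chi(\rho)F,\qquad\Lambda:=49\kappa .
\]
Then $r$ is bounded and $1$-Lipschitz, and $|\nabla r|=1$ almost everywhere on
$\{\chi(\rho)\neq0\}$. Also
\begin{equation}\label{eq:G}
\tfrac12\|F\|^2\le\|G\|^2\le\|F\|^2,\qquad\|\nabla G\|\le49\kappa\|F\| .
\end{equation}
By \eqref{eq:laplace} and density,
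\begin{equation}\label{eq:super}
-\int\nabla r\cdot\nabla g\le\Lambda\int g\qquad\text{for }0\le g\in W^{1,2}.
\end{equation}

\emph{Step 2: heat flow of the exponentials.} Define
\[
w_t^\pm:=e^{-s^2t}P_te^{\pm sr}.
\]
These functions are positive, and smooth for $t>0$. They solve
$\partial_tw=(L-s^2)w$, and (F4) gives $|\nabla\ln w_t^\pm|\le s$. Consequently
\[
\frac{\mathrm d}{\mathrm d\tau}P_\tau\bigl(\ln P_{t-\tau}e^{\pm sr}\bigr)
=-P_\tau\bigl(|\nabla\ln P_{t-\tau}e^{\pm sr}|^2\bigr)\ge-s^2 .
\]
Integrating over $[0,t]$ gives $w_t^\pm\le e^{\pm sP_tr}$, and so
$w_t^-w_t^+\le1$.

Applying \eqref{eq:super} to $e^{sr}g$ gives
\[
-\int\nabla e^{sr}\cdot\nabla g\le(s^2+s\Lambda)\int e^{sr}g
\qquad\text{for }0\le g\in W^{1,2}.
\]
Take $g=P_tg_0$ with $0\le g_0\in\Lip$. The left side is then
$\frac{\mathrm d}{\mathrm dt}\int g_0P_te^{sr}$. Since $g_0$ is arbitrary,
$t\mapsto e^{-s\Lambda t}w_t^+$ is pointwise nonincreasing. Therefore
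\begin{equation}\label{eq:upper}
w_t^-w_{t'}^+\le e^{s\Lambda(t'-t)},\qquad0\le t\le t' .
\end{equation}

\emph{Step 3: a lower bound for the product.} Fix a sign. Put
$g=e^{\mp sr}w_t^\pm>0$ and $y=y_t^\pm:=(1-g)_+\in[0,1]$, so that $y_0^\pm=0$. We
claim that
\begin{equation}\label{eq:loss}
\int G^2y_t^2\le2t\bigl(\|\nabla G\|^2+s\Lambda\|G\|^2+4s\|G\|\|\nabla G\|\bigr).
\end{equation}
Keeping $r$ and $\chi$ fixed and approximating $F$ in $W^{1,2}$, it is enough to
prove this for $F\in\Lip$. For $t>0$, the equation for $w_t^\pm$ gives
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int G^2y^2
=\int\bigl(\nabla(G^2y)\mp sG^2y\nabla r\bigr)\cdot\bigl(\nabla g\pm sg\nabla r\bigr)
+s^2\int G^2yg .
\]
The terms in $s^2$ cancel, because $|\nabla r|=1$ where $G\neq0$. Moreover
$g=1-y$ on $\{y>0\}$, and the integrands vanish almost everywhere outside this
set. Hence
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int G^2y^2
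=-\int\nabla(G^2y)\cdot\nabla y
\pm s\int\nabla r\cdot\bigl(\nabla(G^2y)-y^2\nabla(G^2)\bigr).
\]
The first term equals $\int\bigl(y^2|\nabla G|^2-|\nabla(Gy)|^2\bigr)$, which is
at most $\|\nabla G\|^2$. Applying \eqref{eq:super} to $G^2y$ and to $G^2(1-y)$
gives
\[
\Bigl|\int\nabla r\cdot\nabla(G^2y)\Bigr|\le\Lambda\|G\|^2+\int|\nabla(G^2)| .
\]
Since $\int|\nabla(G^2)|\le2\|G\|\|\nabla G\|$, the claim follows.

By \eqref{eq:G} and $s\ge\kappa$, the right side of \eqref{eq:loss} is at most
$C_1ts\kappa\|G\|^2$. Let $T=c/(s\kappa)$, where $c$ is so small that
$3C_1c\le1/16$ and $e^{147c}\le2$. Then $\int G^2y_t^\pm\le\frac14\|G\|^2$ for
$t\le3T$, by the Cauchy--Schwarz inequality. Also
\[
w_t^-w_{t'}^+\ge(1-y_t^-)(1-y_{t'}^+)\ge1-y_t^--y_{t'}^+ .
\]
Together with \eqref{eq:G} and \eqref{eq:upper}, this gives, for
$0\le t\le t'\le3T$,
\begin{equation}\label{eq:twosided}
w_t^-w_{t'}^+\le2,\qquad
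\int F^2w_t^-w_{t'}^+\ge\tfrac12\|G\|^2\ge\tfrac14\|F\|^2 .
\end{equation}

\emph{Step 4: averaging in time.} Let $\omega(t)=\frac2T\sin^2(\pi t/T)$ on
$[0,T]$. It vanishes at both ends, $\int_0^T\omega\dd t=1$, and
$\int_0^T\omega'^2/\omega\dd t=(2\pi/T)^2$. Define
\[
\phi_-:=\int_0^T\omega(t)\,w^-_{T+t}\dd t,\qquad
\phi_+:=\int_0^T\omega(t)\,w^+_{2T+t}\dd t .
\]
These functions are smooth and positive, with $|\nabla\ln\phi_\pm|\le s$. Let
$u$, $U_\pm$ and $R$ be as in Lemma \ref{lem:rotation}. No time used for $\phi_-$
exceeds a time used for $\phi_+$. So \eqref{eq:twosided} gives $|u|^2\le2$ and
the first inequality in \eqref{eq:wave}.

Integration by parts in $t$ gives
$(L-s^2)\phi_-=-\int_0^T\omega'(t)w^-_{T+t}\dd t$. By the Cauchy--Schwarz
inequality and \eqref{eq:twosided},
\[
|u|^2U_-^2\le\phi_+\int_0^T\frac{\omega'(t)^2}{\omega(t)}\,w^-_{T+t}\dd t
\le2\Bigl(\frac{2\pi}T\Bigr)^2 .
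\]
The same bound holds for $U_+$. Thus $R|u|\le Cs\kappa$ everywhere. By Lemma
\ref{lem:rotation}, $|\nabla u|^2\le2s^2$ and $Lu$ is bounded. All coefficients
in \eqref{eq:rotation} are now bounded, so that inequality extends to
$F\in W^{1,2}$. It gives the second inequality in \eqref{eq:wave}.
\end{proof}

We can now count frequencies. Fix $\kappa\ge h$ and an integer $l$ with
$1\le l\le N([0,\kappa])$. Choose real orthonormal functions $f_1,\dots,f_l$ in
the spectral subspace of $\sqrt H$ for $[0,\kappa]$, and extend them by zero
outside $\Omega$. Then $\|Hf_j\|\le\kappa^2$, and $\|\nabla f_j\|\le\kappa$
because $W\ge0$. The function $F=(\sum_jf_j^2)^{1/2}$ belongs to $W^{1,2}$ and
satisfies $\|F\|^2=l$ and $\|\nabla F\|^2\le\kappa^2l$.

Let $s\ge\kappa$, and let $u$ be given by Lemma \ref{lem:wave}. Since $u$,
$\nabla u$ and $Lu$ are bounded, $uf_j$ lies in the domain of $H$, and
\[
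(H-s^2)(uf_j)=uHf_j-2\nabla u\cdot\nabla f_j-f_j(L+s^2)u .
\]
Hence \eqref{eq:wave} gives
\begin{equation}\label{eq:quasimodes}
\sum_{j=1}^l\|uf_j\|^2\ge\frac l4,\qquad
\sum_{j=1}^l\|(H-s^2)(uf_j)\|^2\le C_2s^2\kappa^2l .
\end{equation}

Let $K=\max\{1,\sqrt{8C_2}\}$, and let $\Pi$ be the spectral projection of
$\sqrt H$ on $[s-K\kappa,s+K\kappa]$. If $\tau\ge0$ lies outside this interval,
then $|\tau^2-s^2|\ge Ks\kappa$. So \eqref{eq:quasimodes} yields
$\sum_j\|(1-\Pi)(uf_j)\|^2\le l/8$. If $(e_\beta)$ is an orthonormal basis of the
range of $\Pi$, then by Bessel's inequality
\[
\frac l8\le\sum_j\|\Pi(uf_j)\|^2
=\sum_\beta\sum_j|\langle f_j,\bar ue_\beta\rangle|^2
\le\sum_\beta\|\bar ue_\beta\|^2\le2\rank\Pi .
\]
Thus $N([s-K\kappa,s+K\kappa])\ge l/16$ for every $s\ge\kappa$.

Given $t\ge0$, apply this with $s=t+3jK\kappa$ for $j=1,\dots,16$. The sixteen
intervals are disjoint and contained in $(t,t+49K\kappa]$. That interval
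therefore carries rank at least $l$. Since $l\le N([0,\kappa])$ was arbitrary,
\eqref{eq:window} holds with $C_0=49K$. \qed

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:dirichlet}}

Let $t>\sqrt{E_k}$ and $\kappa>\max\{h,\sqrt{E_l}\}$. Then $N([0,t])\ge k$ and
$N([0,\kappa])\ge l$. By Theorem \ref{thm:window},
$N([0,t+C_0\kappa])\ge k+l$. Letting $t$ and $\kappa$ decrease to their lower
limits gives \eqref{eq:dirichlet}.

If $l\ge2$, the min--max principle and Cheeger's inequality give
$E_l\ge\lambda_1\ge h^2/4$. If $\mu(\Omega)\le1/2$, the coarea formula gives
\[
h\int f^2\le\int|\nabla(f^2)|\le2\|f\|\|\nabla f\|,\qquad f\in\Lip(\Omega),
\]
so that $E_1\ge h^2/4$. This proves Theorem \ref{thm:dirichlet}.

For $\Omega=\M$ and $W=0$, inequality \eqref{eq:dirichlet} reads
\[
\sqrt{\lambda_{k+l+1}}\le\sqrt{\lambda_k}+C_0\max\{h,\sqrt{\lambda_l}\},
\qquad k,l\ge0 .
\]
Taking $l=0$ gives \eqref{eq:gap}. For $l\ge1$ we have $h\le2\sqrt{\lambda_l}$
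and $\lambda_{k+l}\le\lambda_{k+l+1}$, which gives \eqref{eq:subadd}. Starting
from $\lambda_0=0$ and iterating, we obtain
$\sqrt{\lambda_{jl}}\le2C_0j\sqrt{\lambda_l}$ for all $j\ge1$. The choice
$j=\lceil k/l\rceil\le2k/l$ gives \eqref{eq:ratio}. \qed

\section{Proof of Theorem \ref{thm:multiway}}

Let $B$ have finite perimeter. Choose nonnegative $g_j\in\Lip$ with
$g_j\to\mathbf 1_B$ in $L^1(\mu)$ and $\int|\nabla g_j|\to\Per(B)$. If
$\eta:[0,\infty)\to[0,1]$ is piecewise linear with total variation at most $2$,
then \eqref{eq:trace}, applied to $|\eta'|$, gives
\[
\int|\nabla(\eta(\rho)g_j)|\le\int|\nabla g_j|+\int|\eta'(\rho)|g_j
\le5\int|\nabla g_j|+4h\int g_j .
\]
By (F3), the level sets of $\rho$ are $\mu$-null. Let $j\to\infty$, and then let
$\eta$ tend to the indicator of an interval $S$. Lower semicontinuity of the
total variation gives
\begin{equation}\label{eq:slab}
\Per(B\cap\{\rho\in S\})\le5\,\Per(B)+4h\mu(B).
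\end{equation}

Fix $\beta>h_l$, and note that $\beta>h$. Choose disjoint sets $B_0,\dots,B_l$
of positive measure with $\Per(B_i)\le\beta\mu(B_i)$. Let
$q=\lceil(k+1)/(l+1)\rceil$. The law of $\rho$ has no atoms, so each $B_i$ can be
cut by level sets of $\rho$ into $q$ pieces of equal measure. By \eqref{eq:slab},
each piece has ratio of perimeter to measure at most $9q\beta$. There are
$q(l+1)\ge k+1$ disjoint pieces. Hence $h_k\le9q\beta$, and we let
$\beta\downarrow h_l$. \qed

\section{Proof of Theorem \ref{thm:logconcave}}

Let $\gamma_v$ denote the centred Gaussian measure on $\R^n$ with covariance
$v\,\mathrm{Id}$, and put $\mu_\varepsilon=\mu*\gamma_{\varepsilon^2}$. Its
density is smooth, positive and log-concave, so Conditions \ref{cond:smooth} and
\ref{cond:convex} hold. By Theorem \ref{thm:main}, it suffices to show that
$\lambda_k(\mu_\varepsilon)\to\lambda_k(\mu)$ as $\varepsilon\downarrow0$, for
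each $k$.

We have $\mu_\varepsilon\to\mu$ in total variation. Testing with a fixed
$(k+1)$-dimensional space of functions in $\Lip(\R^n)$ therefore gives
$\limsup_{\varepsilon\downarrow0}\lambda_k(\mu_\varepsilon)\le\lambda_k(\mu)$.

For the other direction, associate with $f\in\Lip(\R^n)$ the function
$\tilde f(x,y)=f(x+\sqrt\varepsilon\,y)$. Then
\[
\int\tilde f^2\dd(\mu\otimes\gamma_\varepsilon)=\int f^2\dd\mu_\varepsilon,\qquad
\int|\nabla\tilde f|^2\dd(\mu\otimes\gamma_\varepsilon)
=(1+\varepsilon)\int|\nabla f|^2\dd\mu_\varepsilon .
\]
The Laplacian of $\gamma_\varepsilon$ has spectral gap $1/\varepsilon$. Below
this value, the Laplacians of $\mu\otimes\gamma_\varepsilon$ and of $\mu$ thus
have the same spectrum, with multiplicities. The min--max principle gives
\[
(1+\varepsilon)\lambda_k(\mu_\varepsilon)\ge\lambda_k(\mu\otimes\gamma_\varepsilon)
\ge\min\{\lambda_k(\mu),1/\varepsilon\},
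\]
which proves the convergence. \qed

\section*{Acknowledgements}

Besides \cite{Yu}, the proof borrows from several sources. The function $u$ in
Lemma \ref{lem:rotation} is the Madelung-type substitution that relates
Schr\"odinger bridges to the Schr\"odinger equation \cite{Zambrini}. Step 1 of
that lemma is a stationary analogue of the Bochner computation along entropic
interpolations \cite{Leonard}. Smoothing distance functions by the heat flow to
gain Hessian bounds is a method of Colding and Naber \cite{CN}. Counting
eigenvalues through Bessel's inequality is in the spirit of Kr\"oger
\cite{Kroger}.

\begin{thebibliography}{99}

\bibitem{BGL} D. Bakry, I. Gentil, and M. Ledoux.
\emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{Buser} P. Buser. A note on the isoperimetric constant.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 15:213--230, 1982.

\bibitem{CL} N. Charalambous and Z. Lu. On the spectrum of the Laplacian.
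\emph{Math. Ann.}, 359:211--238, 2014.

\bibitem{Cheeger} J. Cheeger. A lower bound for the smallest eigenvalue of the
Laplacian. In \emph{Problems in Analysis}, pages 195--199. Princeton Univ. Press,
1970.

\bibitem{CZY} D. Chen, T. Zheng, and H. Yang. Estimates of the gaps between
consecutive eigenvalues of Laplacian. \emph{Pacific J. Math.}, 282:293--311, 2016.

\bibitem{CN} T. H. Colding and A. Naber. Sharp H\"older continuity of tangent
cones for spaces with a lower Ricci curvature bound and applications.
\emph{Ann. of Math.}, 176:1173--1229, 2012.

\bibitem{Funano13} K. Funano. Eigenvalues of Laplacian and multi-way
isoperimetric constants on weighted Riemannian manifolds. arXiv:1307.3919, 2013.

\bibitem{Funano24} K. Funano. A universal inequality for Neumann eigenvalues of
the Laplacian on a convex domain in Euclidean space.
\emph{Canad. Math. Bull.}, 67, 2024.

\bibitem{FS} K. Funano and T. Shioya. Concentration, Ricci curvature, and
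eigenvalues of Laplacian. \emph{Geom. Funct. Anal.}, 23:888--936, 2013.

\bibitem{Gromov} M. Gromov. \emph{Metric Structures for Riemannian and
Non-Riemannian Spaces}, Appendix C. Birkh\"auser, 1999.

\bibitem{HK} E. Heintze and H. Karcher. A general comparison theorem with
applications to volume estimates for submanifolds.
\emph{Ann. Sci. \'Ecole Norm. Sup.}, 11:451--470, 1978.

\bibitem{Kroger} P. Kr\"oger. Upper bounds for the Neumann eigenvalues on a
bounded domain in Euclidean space. \emph{J. Funct. Anal.}, 106:353--357, 1992.

\bibitem{Ledoux} M. Ledoux. Spectral gap, logarithmic Sobolev constant, and
geometric bounds. In \emph{Surveys in Differential Geometry IX}, pages 219--240.
International Press, 2004.

\bibitem{Leonard} C. L\'eonard. On the convexity of the entropy along entropic
interpolations. In \emph{Measure Theory in Non-Smooth Spaces}. De Gruyter, 2017.

\bibitem{Liu} S. Liu. An optimal dimension-free upper bound for eigenvalue
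ratios. arXiv:1405.2213, 2014.

\bibitem{Milman} E. Milman. On the role of convexity in isoperimetry, spectral
gap and concentration. \emph{Invent. Math.}, 177:1--43, 2009.

\bibitem{Morgan03} F. Morgan. Regularity of isoperimetric hypersurfaces in
Riemannian manifolds. \emph{Trans. Amer. Math. Soc.}, 355:5041--5052, 2003.

\bibitem{Morgan05} F. Morgan. Manifolds with density.
\emph{Notices Amer. Math. Soc.}, 52:853--858, 2005.

\bibitem{TZ} Q. Tang and H. Zhang. Sharp ratios for low-index Neumann
eigenvalues on convex domains. Preprint, 2026. Quoted from memory and not used in
any proof.

\bibitem{Wang} J. Wang. The spectrum of the Laplacian on a manifold of
nonnegative Ricci curvature. \emph{Math. Res. Lett.}, 4:473--479, 1997.

\bibitem{Yu} L. Yu. Sharp small-volume isoperimetry from log-Sobolev
inequalities. arXiv preprint, September 2026.

\bibitem{Zambrini} J.-C. Zambrini. Variational processes and stochastic versions
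of mechanics. \emph{J. Math. Phys.}, 27:2307--2330, 1986.

\end{thebibliography}

\end{document}
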